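\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\bCP}{\overline{\mathbb{CP}}^2}
\newcommand{\La}{\Lambda}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\ks}{ks}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{question}[equation]{Question}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\theoremstyle{definition}
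\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\title{Topological four-manifolds up to blow-up}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{57K40, 57N65, 46L80}
\keywords{4-manifolds, blow-up, cancellation, group $C^*$-algebra}

\begin{document}

\begin{abstract}
We classify closed, oriented, topological $4$-manifolds with arbitrary fundamental group $\pi$ up to connected sum with copies of $\bCP$ alone, provided that they contain a spherical class whose square is positive in every unitary representation of $\pi$. Besides the fundamental class and the Kirby--Siebenmann invariant, two invariants are needed. Both are defined over the full group $C^*$-algebra, and we determine the values that they take.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines when two closed, oriented, topological $4$-manifolds become homeomorphic after blowing up, that is after connected sum with copies of $\bCP$. The fundamental group is arbitrary, and the only hypothesis is a form of indefiniteness.

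If both $\CP$ and $\bCP$ may be added, the answer is due to Kreck~\cite{Kreck}. Kasprowski, Powell and Teichner~\cite{KPT} expressed it, for many groups, in terms of the $2$-type. Allowing only $\bCP$ gives a much finer relation. It is the one suggested by birational geometry, it preserves $b^+$, and gauge theoretic invariants survive it. To understand it one has to cancel copies of $\CP$. Cancellation theorems for $S^2\times S^2$ are known for finite groups~\cite{HK} and, in the presence of several summands, for virtually polycyclic groups~\cite{CS,Khan}. They use a stable range condition on $\Z\pi$ and the disc embedding theorem for $\pi$. For general groups, Nicholson~\cite{Nicholson} has shown that no bound for cancellation exists, and a disproof of disc embedding has been announced in~\cite{OpenAI}.

Fix a finitely presented group $\pi$. A \emph{$4$-manifold over $\pi$} is a closed, connected, oriented, topological $4$-manifold $M$ with a map $c\colon M\to B\pi$ inducing an isomorphism of fundamental groups. Homeomorphisms are required to preserve the orientation and the homotopy class of $c$; to forget $c$, divide by $\Aut(\pi)$. Two such manifolds are \emph{blow-up equivalent} if
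\[M\#^s\,\bCP\cong N\#^{s'}\,\bCP\quad\text{for some } s,s'\geq 0.\]
Let $\La:=\Z\pi$ and let $A$ be the full real $C^*$-algebra of $\pi$. We call $x\in\pi_2(M)$ a \emph{positive class} if its equivariant self-intersection $\lambda(x,x)\in\La$ is positive and invertible in $A$. For example, every manifold of the form $M\#\CP$ has a positive class.

To each $M$ we associate a \emph{positive part} $\cP(M)$, which is a projective $A$-module together with a map to the free module on the relators of $\pi$. When two manifolds satisfy \eqref{A1} and \eqref{A2} below, there is also a \emph{torsion} $\tau(M,N)$ in a quotient $K_1(A)/\Gamma(M)$ of the topological $K$-group $K_1(A)$. Both are described in Section~\ref{sec:defs}.

\begin{theoremalph}\label{thm:A}
Let $M$ and $N$ be $4$-manifolds over $\pi$, and suppose that $M$ has a positive class. Then $M$ and $N$ are blow-up equivalent if and only if
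\begin{enumerate}[(i)]
\item\label{A1} $c_*[M]=c_*[N]\in H_4(\pi;\Z)$ and $\ks(M)=\ks(N)$;
\item\label{A2} $\cP(M)$ and $\cP(N)$ are equivalent; and
\item\label{A3} $\tau(M,N)=0$.
\end{enumerate}
\end{theoremalph}

Theorem~\ref{thm:B} below gives the range of the invariants. The following consequence does not mention them. The \emph{topological stable rank} of $A$ is the least $s$ for which the left invertible columns are dense in $A^s$.

\begin{corollary}\label{cor:tsr}
Suppose that $A$ has topological stable rank at most $s$, and that $\pi_2(M)$ contains $s$ classes whose intersection matrix is positive and invertible over $A$. Then the blow-up equivalence class of $M$ is determined by $c_*[M]$, $\ks(M)$ and $b^+(M)$.
\end{corollary}

For trivial $\pi$ this reflects the fact that an indefinite unimodular form over $\Z$ is determined, after adding $(-1)$, by the real form that it spans. Theorem~\ref{thm:A} extends this principle to all groups, with $A$ in the role of $\R$.

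\subsection{The invariants}\label{sec:defs}

A \emph{stable homeomorphism} from $M$ to $N$ is a homeomorphism
\begin{equation}\label{eq:stable}
h\colon M\#^r\,\CP\#^s\,\bCP\longrightarrow N\#^{r'}\,\CP\#^{s'}\,\bCP.
\end{equation}
Our starting point is the following theorem; see \cite[Sections~1.5 and~2]{KPT} for this version.

\begin{theorem}[Kreck~\cite{Kreck}]\label{thm:Kreck}
Two $4$-manifolds $M$ and $N$ over $\pi$ are stably homeomorphic if and only if $c_*[M]=c_*[N]$ and $\ks(M)=\ks(N)$.
\end{theorem}

Fix a presentation of $\pi$ with $n$ generators and $\ell$ relators, let
\[\Q\pi^\ell\xrightarrow{\,d_2\,}\Q\pi^n\xrightarrow{\,d_1\,}\Q\pi\]
be its chain complex, and put $J:=\ker d_2$. Regard a unitary representation $H$ of $\pi$ as an $A$-module. A \emph{cocycle} is an $A$-linear map $z\colon A^\ell\to H$, for some $H$, that vanishes on $J$. It has a class $[z]\in H^2(\pi;H)$. For $\alpha\in H_4(\pi;\Z)$, the inner product of $H$ gives a real number $\alpha(z):=\langle[z]\cup[z],\alpha\rangle$.

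\begin{definition}
Let $P$ be a finitely generated projective $A$-module. A linear map $p\colon P\to A^\ell$, or the pair $(P,p)$, is \emph{admissible} for $\alpha$ if
\[\alpha(z)<0\quad\text{for every nonzero cocycle $z$ with $z\circ p=0$.}\]
An \emph{equivalence} $(P,p)\to(P',p')$ is an isomorphism $f\colon P\to P'$ such that $p$ and $p'f$ are joined by a path of admissible maps.
\end{definition}

In Section~\ref{sec:positive} we put the rational chain complex of $\wt M$ in a form where the module $F$ of $2$-chains carries a nonsingular hermitian form, and the boundary map factors through a map $e\colon F\to\Q\pi^\ell$. Let $P(M)$ be a maximal positive summand of $F\otimes A$, and let $p_M$ be the restriction of $e$. Then $\cP(M):=(P(M),p_M)$ is admissible for $c_*[M]$. For smooth $M$, one may think of $P(M)$ as a finitely generated substitute for the self-dual $2$-forms on $\wt M$.

A stable homeomorphism \eqref{eq:stable} induces a homotopy class of isomorphisms
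\[h_+\colon P(M)\oplus A^r\longrightarrow P(N)\oplus A^{r'}.\]
If $f\colon\cP(M)\to\cP(N)$ is an equivalence, then $r=r'$ and we put
\[\tau(f,h):=[h_+^{-1}\circ(f\oplus 1)]\in K_1(A).\]
This is additive under composition. Hence its values for $N=M$ form a subgroup $\Gamma(M)\leq K_1(A)$, and the class $\tau(M,N)\in K_1(A)/\Gamma(M)$ of $\tau(f,h)$ does not depend on $f$ or $h$.

\begin{theoremalph}\label{thm:B}
Let $M$ be a $4$-manifold over $\pi$.
\begin{enumerate}[(i)]
\item\label{B1} A pair $(P,p)$ admissible for $c_*[M]$ is equivalent to $\cP(N)$, for some $N$ stably homeomorphic to $M$, if and only if $P\oplus A^r\cong P(M)\oplus A^{r'}$ for some $r,r'$.
\item\label{B2} Every element of $K_1(A)/\Gamma(M)$ is $\tau(M,N)$ for some $N$.
\item\label{B3} $M$ has a positive class if and only if $\cP(M)$ is equivalent to a pair of the form $(P'\oplus A,(p',0))$.
\end{enumerate}
\end{theoremalph}

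\subsection{Necessity of the hypothesis and of the positive part}

Some hypothesis is needed in Theorem~\ref{thm:A}, even for the trivial group. The simply connected manifold with form $-E_8\oplus-E_8$ has the same invariants as $S^4$. The two are not blow-up equivalent, since definite lattices decompose uniquely.

Nor can $\cP(M)$ be replaced by $b^+(M)$.

\begin{example}\label{ex:P}
For every $j$ there are a hyperbolic group $\pi$ and two $4$-manifolds over $\pi$ with positive classes, and with the same $c_*[M]$, $\ks$ and $b^+$, whose positive parts remain inequivalent after connected sum with $j$ copies of $\CP$. This is proved in Section~\ref{sec:examples}.
\end{example}

\subsection{Is the torsion required?}

For many groups it is not.

\begin{corollary}\label{cor:notorsion}
If $A^\times\to K_1(A)$ is onto, then condition \eqref{A3} can be omitted from Theorem~\ref{thm:A}. This holds for finite groups, and for groups with the Haagerup property of cohomological dimension at most four.
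\end{corollary}

The latter class includes free groups, surface groups, and the groups of closed hyperbolic $3$- and $4$-manifolds. In general the torsion can take infinitely many values.

\begin{example}\label{ex:tau}
For the group of Example~\ref{ex:P} there are infinitely many stably homeomorphic $4$-manifolds over $\pi$ with positive classes and equivalent positive parts, no two of which are blow-up equivalent, even after connected sum with $j$ copies of $\CP$.
\end{example}

We compute $\Gamma(M)$ for the groups in Corollary~\ref{cor:notorsion} and for torsion-free hyperbolic groups of cohomological dimension at most four (Proposition~\ref{prop:Gamma}). We have not computed it for all groups.

\begin{question}
For a stable self-homeomorphism $h$ of $M$, does $\tau(1,h)$ modulo $\pm\pi$ depend only on the bordism class over $B\pi$ of the mapping torus of $h$?
\end{question}

\subsection{Positive frames and the proof of Theorem~\ref{thm:A}}

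Write $L(X):=\pi_2(X)\otimes\Q$. A \emph{positive frame} is a tuple $x=(x_1,\dots,x_r)$ in $L(X)$ whose intersection matrix $\lambda(x,x)$ is positive and invertible in $M_r(A)$. Two positive frames are \emph{homotopic} if they are joined by a piecewise linear path, with vertices in $L(X)^r$, along which this condition holds. Positivity is an open condition, and the main geometric result says that it alone controls cancellation.

\begin{theorem}\label{thm:cancel}
Suppose that $X=M\#^r\,\CP=N\#^r\,\CP$, and let $x$ and $x'$ be the frames given by the projective lines of the two decompositions. If $x$ and $x'$ are homotopic and $M$ has a positive class, then $M$ and $N$ are blow-up equivalent.
\end{theorem}

A positive element of $\Q\pi$ is a sum of hermitian squares. So a large multiple of a positive class can be corrected, by adding exceptional classes, to have square~$1$. After more blow-ups the corrected class is carried by a simply connected submanifold, where Freedman's theory represents it by an embedded sphere. We follow a homotopy of frames by a sequence of such spheres, exchanging one at a time. Theorem~\ref{thm:A} then follows from a lifting property, which turns homotopies of admissible maps into homotopies of frames.

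\subsection{Additional remarks}

\subsubsection*{Sources of the methods}
The sums of squares lemma is standard in noncommutative real algebraic geometry~\cite{Schmudgen,NT,Ozawa}. The splitting of a hermitian form over a $C^*$-algebra into definite parts is familiar from the work of Mishchenko and Karoubi; see~\cite{Rosenberg}. Tubing and capped surfaces come from~\cite{FQ}. Proving cancellation by connecting two summands through a chain of disjoint ones is modelled on~\cite{GRW}. Stably trivial vector bundles were used to obstruct cancellation of $4$-manifolds, by a different construction, in~\cite{Nicholson}.

\subsubsection*{Smooth manifolds}
Theorem~\ref{thm:A} has no smooth analogue, because Seiberg--Witten invariants persist under blowing up. The proof uses Freedman's embedding theorem only in simply connected manifolds.

\subsubsection*{Organisation of the paper}
Section~\ref{sec:conventions} contains conventions and two lemmas on positivity. Section~\ref{sec:spheres} constructs embedded spheres, and Section~\ref{sec:exchange} proves Theorem~\ref{thm:cancel} and Corollary~\ref{cor:tsr}. The positive part is defined in Section~\ref{sec:positive}, the lifting property is proved in Section~\ref{sec:lifting}, and Theorems~\ref{thm:A} and~\ref{thm:B} follow in Section~\ref{sec:proof}. Section~\ref{sec:examples} contains the computations and examples.

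\section{Conventions}\label{sec:conventions}

Modules are right modules, the involution is $g^*=g^{-1}$, and forms are conjugate linear in the first variable. We write $G>0$ if $G$ is positive and invertible over $A$. Equivalently, $\omega(G)>0$ for every state $\omega$ of the complexified matrix algebra. Finitely generated projective $A$-modules are given Hilbert module structures when needed, with adjoint $*$. The symbol $\dagger$ denotes the adjoint with respect to a form that may be indefinite. An $r$-tuple in a hermitian $A$-module $F$ is regarded as a map $x\colon A^r\to F$, and is a positive frame if $x^\dagger x>0$.

\begin{remark}\label{rem:approx}
Let $F$ be a finitely generated projective hermitian $A$-module and let $V\subseteq F$ be a $\Q\pi$-submodule. Then $V$ is dense in $VA$, and positive frames form an open set. So a continuous path of positive frames in $VA$, with endpoints in $V$, can be replaced by a piecewise linear one with the same endpoints and with all vertices in $V$.
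\end{remark}

\begin{lemma}\label{lem:transport}
Let $F$ be a finitely generated projective $A$-module with a hermitian form, possibly singular, and let $x_t$ be a piecewise linear path of positive frames in $F$. There is a continuous path $U_t\in\Aut_A(F)$ with $U_0=1$ that maps $x_0^\perp$ isometrically onto $x_t^\perp$.
\end{lemma}

\begin{proof}
Solve the linear equation $\dot U=-x(x^\dagger x)^{-1}\dot x^\dagger U$. Then $x^\dagger U$ is constant, so $U_t(x_0^\perp)=x_t^\perp$. The image of $\dot U$ lies in the span of $x_t$, so the form is preserved on $x_0^\perp$.
\end{proof}

\begin{lemma}\label{lem:sos}
Let $h\in\Q\pi$ with $h>0$. For every sufficiently large and sufficiently divisible integer $m$ there are $w_1,\dots,w_q\in\La$ with $m^2h-3=\sum w_i^*w_i$.
\end{lemma}

\begin{proof}
Let $\Sigma\subseteq\R\pi$ be the cone of sums of hermitian squares. Since $(1\pm g)^*(1\pm g)=2\pm(g+g^{-1})$, we have $\varepsilon+f\in\Sigma$ whenever $f=f^*$ and $\|f\|_1\leq\varepsilon$. If $f$ and $\varepsilon$ are rational, the squares can be taken in $\Q\pi$.

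Choose a rational $\varepsilon>0$ with $h>2\varepsilon$. Suppose that $h-2\varepsilon\notin\Sigma$. As $1$ is an interior point of $\Sigma$ among hermitian elements, the Hahn--Banach theorem gives a functional $\omega$ with $\omega(\Sigma)\geq0$, $\omega(1)=1$ and $\omega(h)\leq2\varepsilon$. Its GNS representation contradicts $h>2\varepsilon$. Thus $h-2\varepsilon=\sum v_i^*v_i$ with $v_i\in\R\pi$.

Approximate the $v_i$ rationally, with total error of $\ell^1$-norm less than $\varepsilon$. By the first paragraph, $h-\varepsilon$ is a sum of hermitian squares in $\Q\pi$. Now let $m$ clear all denominators, with $m^2\varepsilon-3$ a nonnegative integer.
\end{proof}

A \emph{sphere} always means a locally flat embedded $2$-sphere, with an orientation and a lift to the universal cover. We use that connected noncompact $4$-manifolds are smoothable, that locally flat surfaces have normal bundles, and that they can be made transverse by a small isotopy \cite[Sections~8.2, 9.3 and~9.5]{FQ}.

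If $X'$ is a $q$-fold blow-up of $X$, then $\pi_2(X')=\pi_2(X)\oplus\La^q$, where the second summand is spanned by the exceptional classes and has the form $-w^*w'$. Blow-ups are made away from all spheres already constructed, unless we say otherwise.

\section{Embedding spheres after blowing up}\label{sec:spheres}

We need the simply connected case of \cite[Theorem~10.5]{FQ}; see also~\cite{Stong}.

\begin{theorem}[Freedman--Quinn]\label{thm:FQ}
Let $V$ be a compact, simply connected $4$-manifold and let $x\in H_2(V)$. Suppose there are $y,z\in H_2(V)$ with $x\cdot y=\pm1$ and $x\cdot z\not\equiv z\cdot z\pmod 2$. Then $x$ is represented by a sphere.
\end{theorem}

\begin{lemma}\label{lem:embed}
Let $Y$ be a connected, oriented, noncompact $4$-manifold without boundary, and let $K\subseteq Y$ be closed and nowhere dense. Let $u\in\pi_2(Y)$ satisfy $\lambda(u,u)\in\Z$. After blowing up finitely many points outside $K$, there is a sphere representing the sum of $u$ and one of the new exceptional classes.
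\end{lemma}

\begin{proof}
Smooth $Y$ and represent $u$ by a generic immersion. In Wall's formula $\lambda(u,u)=\mu+\mu^*+e(\nu)$, the self-intersection number $\mu$ lies in $\Z[\pi_1Y]/(g-g^{-1})$, and $\mu\mapsto\mu+\mu^*$ is injective on this group. So $\mu$ is an integer, and after adding local kinks it is zero.

Pair the double points by disjoint, null-homotopic Whitney circles. Remove each pair by adding a tube along one of its two Whitney arcs. This gives an embedded oriented surface. Because the Whitney circles are null-homotopic, the surface lifts to the universal cover, and the lift is homologous to $u$.

After a small isotopy, blow up a point of this surface outside $K$. Let $\Sigma$ be the proper transform and $E$ the exceptional sphere. The meridian of $\Sigma$ bounds a disc in $E\setminus\Sigma$, so removing $\Sigma$ does not change the fundamental group. Choose a standard system of curves generating $\pi_1(\Sigma)$ and missing $E$. Their push-offs are null-homotopic in the complement of $\Sigma$. Hence the curves bound immersed discs that meet $\Sigma$ only along their boundaries.

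Put these discs and $E$ in general position, move their double points and mutual interior intersections off $K$, and blow up all of these points. The proper transforms of the discs and of $E$ are embedded, and they are disjoint away from $\Sigma$. Their union with $\Sigma$ is therefore simply connected. Let $V$ be a regular neighbourhood of this union, blown up once more away from it.

Apply Theorem~\ref{thm:FQ} with $x=[\Sigma]$, with $y$ the proper transform of $E$, and with $z$ the last exceptional class. Since $V$ lifts to the universal cover, the resulting sphere has the same class there as $\Sigma$, which is the required one.
\end{proof}

Now fix a $4$-manifold $X$ over $\pi$, and let $X'$ be a blow-up of $X$. A finite set of spheres in $X'$ is \emph{negligible} if any two of them meet in finitely many points, and the complement of their union has fundamental group $\pi$. By general position, subsets of negligible sets are negligible.

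A \emph{system} is a finite set of disjoint spheres of self-intersection $+1$. The boundary of a tubular neighbourhood of such a sphere is $S^3$, so systems are negligible. Collapsing each sphere of a system $\cT$ to a point gives a $4$-manifold $X'/\cT$ over $\pi$, with $X'=(X'/\cT)\#^{|\cT|}\,\CP$.

A \emph{configuration} is a negligible set of spheres whose exceptional components, in $\La^q\subseteq\pi_2(X')$, are the columns of a matrix with a left inverse over $\La$. The empty set is a configuration, and so is any subset of a configuration.

\begin{lemma}\label{lem:add}
Let $\cS$ be a configuration and $\cT$ a negligible set in $X'$. Let $v\in L(X')$ be orthogonal to every sphere of $\cT$, with $\lambda(v,v)>0$. Then for arbitrarily large $m$, some further blow-up contains a sphere $S$ of self-intersection $+1$ such that:
\begin{enumerate}[(i)]
\item $[S]=mv+w$, where $w$ lies in the span of the new exceptional classes;
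\item $S$ is disjoint from $\cT$; and
\item $\cS\cup\{S\}$ is a configuration.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $m$ as in Lemma~\ref{lem:sos} for $h=\lambda(v,v)$, and such that $mv$ is integral. After blowing up, we obtain a class $u=mv+(w_1,\dots,w_q)$ with $\lambda(u,u)=3$, orthogonal to $\cT$. We continue to write $X'$ for the ambient manifold.

Let $Y$ be the complement of $\cT$ and of one further point. In the exact sequence
\[\pi_2(Y)=H_2(Y;\La)\longrightarrow H_2(X';\La)\longrightarrow H_2(X',Y;\La)\cong\La^{|\cT|},\]
the second map is given by intersection with the spheres of $\cT$. So $u$ comes from $\pi_2(Y)$. Apply Lemma~\ref{lem:embed}, with $K$ the part of $Y$ covered by earlier spheres. It gives a sphere of self-intersection $2$ disjoint from $\cT$. Make this sphere transverse to $\cS$, blow up one of its points that lies on no earlier sphere, and let $S$ be the proper transform. Then (i) and (ii) hold.

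The last exceptional sphere misses $\cS$ and meets $S$ once. So the meridian of $S$ is null-homotopic in the complement of $\cS\cup\{S\}$, and this set is negligible. The row of the last exceptional class in the matrix of exceptional components is $(0,\dots,0,\pm g)$ with $g\in\pi$. Together with the old left inverse, it gives a left inverse of the enlarged matrix.
\end{proof}

For $\delta>0$, a \emph{$\delta$-lift} of $y\in L(X)$ is a sphere of self-intersection $+1$ in a blow-up of $X$ whose class is $my+w$, with $w\in\La^q$, $m>0$ and $m^{-2}<\delta$.

\begin{lemma}\label{lem:extend}
Let $(y_1,\dots,y_k,y)$ be a frame in $L(X)$ whose intersection matrix is $>\delta$. Let $S_1,\dots,S_k$ be disjoint $\delta$-lifts of $y_1,\dots,y_k$ that belong to a configuration $\cS$. After blowing up, there is a $\delta$-lift $S$ of $y$ disjoint from $S_1,\dots,S_k$ such that $\cS\cup\{S\}$ is a configuration.
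\end{lemma}

\begin{proof}
By Lemma~\ref{lem:add} it suffices to find $w\in\Q\pi^q$ such that $v=y+w$ is positive and orthogonal to the $S_i$.

Write $[S_i]=m_iy_i+w_i$. Let $W$ be the matrix with columns $w_i$, let $D=\diag(m_i)$, let $G=(\lambda(y_i,y_j))$, and let $g$ be the column $(\lambda(y_i,y))$. We need
\[W^*w=Dg\qquad\text{and}\qquad\lambda(y,y)-w^*w>0.\]
The $S_i$ are orthonormal, so $W^*W=D(G-D^{-2})D>0$. Over $A$, the equation has the solution $w_0=W(W^*W)^{-1}Dg$, and
\[\lambda(y,y)-w_0^*w_0=\lambda(y,y)-g^*(G-D^{-2})^{-1}g.\]
This is a Schur complement of the matrix $\left(\begin{smallmatrix}G-D^{-2}&g\\ g^*&\lambda(y,y)\end{smallmatrix}\right)$, which is $>0$ because $D^{-2}<\delta$. So the inequality holds for $w_0$.

Let $B$ be a left inverse of $W$ over $\La$, and let $w'\in\Q\pi^q$ be close to $w_0$. Then $w=w'+B^*(Dg-W^*w')$ lies in $\Q\pi^q$, solves the equation exactly, and is still close to $w_0$.
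\end{proof}

\begin{proposition}\label{prop:split}
Every positive frame $y$ in $L(X)$ is homotopic, in some blow-up of $X$, to the frame of classes of a system. In particular, if $y$ has $r$ entries, that blow-up has the form $N\#^r\,\CP$.
\end{proposition}

\begin{proof}
Choose $\delta>0$ with $\lambda(y,y)>\delta$, and apply Lemma~\ref{lem:extend} $r$ times to obtain a system with classes $m_iy_i+w_i$. Shrinking the $w_i$ to zero increases the intersection matrix, and rescaling the entries then gives $y$.
\end{proof}

\section{Exchanging spheres}\label{sec:exchange}

Two systems $\cT$ and $\cT'$ of $k$ spheres differ by an \emph{exchange} if they have $k-1$ spheres in common. Collapsing just those $k-1$ spheres shows that
\begin{equation}\label{eq:exchange}
(X'/\cT)\#\CP\cong(X'/\cT')\#\CP.
\end{equation}

\begin{proposition}\label{prop:exchange}
Let $\cT$ and $\cT'$ be systems of $k\geq1$ spheres in $X$ whose classes form homotopic frames $z$ and $z'$. Then $(X/\cT)\#\CP$ and $(X/\cT')\#\CP$ are blow-up equivalent.
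\end{proposition}

\begin{proof}
By \eqref{eq:exchange} it is enough to join $\cT$ to $\cT'$ by exchanges in a blow-up of $X$. Subdivide the homotopy finely and move the entries one at a time. This gives $\delta>0$ and frames $z=y^0,y^1,\dots,y^j=z'$ in $L(X)$, all with intersection matrix $>\delta$, such that consecutive frames differ in one entry. Throughout the proof, $\cS$ denotes the configuration of all new spheres constructed so far. Initially it is empty.

\emph{Step 1.} The class $z_i$ is orthogonal to the other spheres of $\cT$, and to every lift of another entry of $z$. So Lemma~\ref{lem:add}, with $v=z_i$, lets us exchange the spheres of $\cT$ one at a time for $\delta$-lifts of the $z_i$ belonging to $\cS$. In the same way, exchange $\cT'$ for a system $V_1,\dots,V_k\in\cS$ of $\delta$-lifts of $z'$.

\emph{Step 2.} Suppose that we have reached a system in $\cS$ of $\delta$-lifts of $y^i$. Discard the sphere corresponding to the entry that changes, and apply Lemma~\ref{lem:extend} to the remaining ones. This is an exchange, and it gives a system in $\cS$ of $\delta$-lifts of $y^{i+1}$. We arrive at a system $U_1,\dots,U_k\in\cS$ of $\delta$-lifts of $z'$.

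\emph{Step 3.} It remains to join the $U_i$ to the $V_i$. Construct spheres $R_1,\dots,R_k$ in turn, where $R_i$ is given by Lemma~\ref{lem:add} for $v=z'_i$ and the set
\[\{U_l,V_l: l\neq i\}\cup\{R_l:l<i\}.\]
This set is negligible because it is contained in $\cS$. It is orthogonal to $z_i'$ because $z'$ is orthonormal. Now $R_i$ is disjoint from $U_l$, $V_l$ and $R_l$ for all $l\neq i$. So we can exchange the $U_i$ one at a time for the $R_i$, and then the $R_i$ for the $V_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cancel}]
We may blow up $M$ and $N$ simultaneously. By Proposition~\ref{prop:split}, assume that $M=M_0\#\CP$, and let $y$ be the class of the line in this summand.

Choose a map from a finitely generated free $\Q\pi$-module to $L(X)$ whose image contains $y$ and the vertices of the homotopy from $x$ to $x'$. Pull back the form and extend scalars to $A$. Transport $y$ along the homotopy by Lemma~\ref{lem:transport}, and approximate as in Remark~\ref{rem:approx}. This shows that $(x,y)$ is homotopic to a positive frame $(x',y')$ in $L(X)$. Subtracting from $y'$ its projection to the span of $x'$ is a further linear homotopy of positive frames. So we may assume that $y'\in L(N)$.

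By Proposition~\ref{prop:split} applied to $N$, after more blow-ups $N=N_0\#\CP$, and $y'$ is homotopic in $L(N)$ to the class $y''$ of the line. Thus $(x,y)$ and $(x',y'')$ are homotopic frames of systems. Proposition~\ref{prop:exchange} shows that $M_0\#\CP$ and $N_0\#\CP$ are blow-up equivalent.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tsr}]
Let $N$ have the same three invariants as $M$. By Theorem~\ref{thm:Kreck}, after blowing up, $M\#^r\,\CP=N\#^r\,\CP$ for some $r$. By induction it suffices to treat $r=1$. By Proposition~\ref{prop:split} we may assume that $M=M_0\#^s\,\CP$. Write the line of the second decomposition as
\[x'=(u,v,t)\in L(M_0)\oplus\Q\pi^s\oplus\Q\pi.\]
After a small homotopy $v$ is left invertible over $A$, so $v^*v>0$. For large $c$, the piecewise linear path through $(u,v,t)$, $(u,cv,t)$, $(0,cv,0)$ and $(0,0,1)=x$ consists of positive vectors. Now apply Theorem~\ref{thm:cancel}.
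\end{proof}

\section{The positive part of a 4-manifold}\label{sec:positive}

Let $D$ be a complex of finitely generated projective $\Q\pi$-modules in degrees $0$ to $4$, and let $D^\vee$ be its dual, with $D_i^\vee=D_{4-i}^*$. Call $D$ \emph{standard} if both $D$ and $D^\vee$ have $H_1=0$ and agree with $d_1\colon\Q\pi^n\to\Q\pi$ in degrees $1$ and $0$. A chain map between standard complexes is \emph{normal} if it is the identity in all degrees other than~$2$.

\begin{lemma}\label{lem:normal}
Let $f$ be a chain equivalence between standard complexes such that $f$ and $f^\vee$ induce the identity on $H_0=\Q$. Then $f$ is homotopic to a normal map. A normal chain equivalence is an isomorphism.
\end{lemma}

\begin{proof}
As in the fundamental lemma of homological algebra, there is a homotopy that makes $f$ the identity in degrees $0$ and $1$ and changes it only in degrees at most~$2$. Then do the same for $f^\vee$. The cone of a normal map $f$ is chain equivalent to the cone of $f_2$, which proves the last statement.
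\end{proof}

\begin{proposition}\label{prop:model}
For every $4$-manifold $M$ over $\pi$ there is a \emph{model}, consisting of a finitely generated projective $\Q\pi$-module $F$ with a nonsingular hermitian form and a map $e\colon F\to\Q\pi^\ell$. Put $\partial:=d_2e$ and $Z:=\ker\partial$. Models have the following properties.
\begin{enumerate}[(i)]
\item\label{m1} $\im\partial=\im d_2$, $\partial\partial^\dagger=0$, and $Z/\im\partial^\dagger$ is identified isometrically with $L(M)$.
\item\label{m2} For $\alpha=c_*[M]$ and every cocycle $z\in H^\ell$, we have $\langle z\,ee^\dagger,z\rangle=\alpha(z)$.
\item\label{m3} With the map $(e,0)$, the forms $F\oplus(1)$ and $F\oplus(-1)$ are models of $M\#\CP$ and $M\#\bCP$ respectively.
\item\label{m4} Given models $F$ and $F'$, a homeomorphism $h\colon M\to M'$ induces an isometry $\wt h\colon F\to F'$ with $\partial'\wt h=\partial$ that induces $h_*$ on $L(M)$. Any two such isometries are joined by a path of isometries over $A$.
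\end{enumerate}
\end{proposition}

\begin{proof}
The complex $C_*(M;\Q\pi)$ is equivalent to a finitely generated projective complex $C$ in degrees $0$ to $4$. Choose a chain map $j$ from $(\Q\pi^n\to\Q\pi)$ to $C$ inducing the identity on $H_0$. Replace $C_1\to C_0$ by $d_1$, and replace $C_2$ by
\[\{(c,x)\in C_2\oplus\Q\pi^n : dc=jx,\ d_1x=0\}.\]
This is the module of $2$-cycles of the cone of $j$. The cone is exact below degree $2$, so the module is finitely generated projective. The new complex is equivalent to $C$ and is unchanged in degrees $3$ and $4$. By Poincar\'e duality the same procedure applies to the dual complex. We obtain a standard complex $D\simeq C_*(M;\Q\pi)$ for which cap product with $[M]$ is an equivalence $\varphi\colon D^\vee\to D$ inducing the identity on $H_0$.

With the usual signs absorbed into $\varphi$, we have $\varphi^\vee\simeq\varphi$. Make $\varphi$ normal by Lemma~\ref{lem:normal}, and then replace it by $\frac12(\varphi+\varphi^\vee)$. Now $\varphi_2$ is a hermitian isomorphism. A model is any $(F,e)$ obtained from such $D$ and $\varphi$ by taking $F=D_2$ with the form $\varphi_2^{-1}$, and letting $e$ be a lift of the boundary map $\partial\colon D_2\to D_1$ through $d_2$.

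Since $\varphi$ is a chain map, the boundary map $D_3\to D_2$ is $\partial^\dagger$. This gives \eqref{m1}. The cochain $ze$ represents $c^*[z]\in H^2(M;H)$, and $\varphi_2$ computes the cup product pairing. This gives \eqref{m2}. Connected sum with a projective plane adds an orthogonal free summand in degree $2$, which gives \eqref{m3}.

For \eqref{m4}, let $f\colon D\to D'$ be induced by $h$. Since $f\varphi f^\vee\simeq\varphi'$, Lemma~\ref{lem:normal} lets us take $f$ normal. Then $g=f\varphi f^\vee(\varphi')^{-1}$ is normal and homotopic to the identity, and $g_2$ is self-adjoint. The map $g_2-1$ sends $F'$ to $Z'$, sends $Z'$ to $\im\partial'^\dagger$, and kills $\im\partial'^\dagger$. Thus $(g_2-1)^3=0$, and the binomial series defines $g_2^{-1/2}$ over $\Q\pi$. The isometry $\wt h=g_2^{-1/2}f_2$ is as required. Two such isometries differ by an isometry $u$ with $(u-1)^3=0$, for the same reason, and $\exp(t\log u)$ joins $1$ to $u$.
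\end{proof}

Write $F_A:=F\otimes A$. By functional calculus, $F_A$ is the orthogonal sum of a positive definite module $F_+$ and a negative definite module $F_-$. For a finitely generated projective $P$, a map $\iota=(\iota_+,\iota_-)\colon P\to F_A$ with $\iota^\dagger\iota>0$ has split injective component $\iota_+$. We call $\iota$ a \emph{polarisation} if moreover $\iota(P)^\perp$ is negative definite.

This holds if and only if $\iota_+$ is an isomorphism, and then $\iota(P)$ is the graph of a strict contraction $F_+\to F_-$. Three facts follow.
\begin{itemize}
\item Polarisations form an open set.
\item A path of maps with $\iota^\dagger\iota>0$ that starts at a polarisation consists of polarisations.
\item For polarisations $\iota\colon P\to F_A$ and $\iota'\colon P'\to F_A$, there is a unique homotopy class of isomorphisms $g\colon P\to P'$ for which $\iota$ and $\iota'g$ are homotopic through polarisations.
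\end{itemize}

\begin{lemma}\label{lem:adm}
If $\iota$ is a polarisation, then $e\iota$ is admissible for $c_*[M]$.
\end{lemma}

\begin{proof}
Let $z\neq0$ be a cocycle with $ze\iota=0$. The functional $ze$ is nonzero, because $\im\partial=\im d_2$. It factors through the negative definite summand $\iota(P)^\perp$, so the dual form is negative on it. Hence $\alpha(z)<0$ by Proposition~\ref{prop:model}\eqref{m2}.
\end{proof}

\begin{definition}
Choose a model of $M$ and a polarisation $\iota_M\colon P(M)\to F_A$, and put $p_M:=e\iota_M$. For a stable homeomorphism \eqref{eq:stable}, let $h_+$ be the isomorphism for which $\wt h\circ(\iota_M\oplus1_{A^r})$ and $(\iota_N\oplus1_{A^{r'}})\circ h_+$ are homotopic through polarisations.
\end{definition}

Write $p\equiv p'$ if $p-p'$ takes values in $JA\subseteq A^\ell$. Cocycles do not distinguish such maps, so if one is admissible then the segment between them consists of admissible maps. Since $e'\wt h\equiv e$, Lemma~\ref{lem:adm} shows that $h_+$ is an equivalence $\cP(M)\to\cP(N)$ when $r=r'=0$. Thus $\cP(M)$ is independent of the choices and is invariant under blowing up. Also $h\mapsto h_+$ respects composition and stabilisation, as used in Section~\ref{sec:defs}.

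Tensoring the exact sequence $Z\to F\to\Q\pi^\ell/J\to0$ with $A$ gives
\begin{equation}\label{eq:ZA}
\{x\in F_A : e(x)\in JA\}=ZA.
\end{equation}

\section{Lifting homotopies of admissible maps}\label{sec:lifting}

Fix a model $(F,e)$ of a $4$-manifold over $\pi$, and put $a:=ee^\dagger\in M_\ell(\Q\pi)$.

\begin{lemma}\label{lem:finsler}
A compact set of maps $p\colon P\to A^\ell$ consists of admissible maps if and only if there are $c\geq1$ and a matrix $\nu$ with columns in $J$ such that
\[c^2pp^*+\nu\nu^*-a>0\]
for every $p$ in the set. In particular, admissible maps form an open set.
\end{lemma}

\begin{proof}
Evaluating the inequality on a cocycle shows that it is sufficient.

Conversely, by the GNS construction every state $\omega$ of $M_\ell(A\otimes\C)$ has the form $\omega(x)=\langle zx,z\rangle$ for a unit vector $z\in H^\ell$. Consider the compact space of pairs $(\omega,p)$ with $\omega(a)\geq0$. If $\omega(pp^*)=0$ and $\omega(vv^*)=0$ for all $v\in J$, then $z$ is a cocycle with $zp=0$ and $\alpha(z)\geq0$, which is excluded. By compactness there are $\varepsilon>0$ and a matrix $\nu_0$ with columns in $J$ such that $\omega(pp^*+\nu_0\nu_0^*)\geq\varepsilon$ on this space. Take an integer $c\geq1$ with $c^2\varepsilon>\|a\|$, and let $\nu=c\nu_0$. Then every state is strictly positive on $c^2pp^*+\nu\nu^*-a$.
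\end{proof}

\begin{proposition}\label{prop:lift}
Let $\iota_s\colon P\to F_A$ be a continuous family of polarisations, with $s$ in a compact space. Let $p_{s,t}$, $t\in[0,1]$, be a continuous family of admissible maps with $p_{s,0}=e\iota_s$, which is piecewise linear in $t$ with fixed break points. Then there is a continuous family of polarisations $\iota_{s,t}$ with
\[\iota_{s,0}=\iota_s\qquad\text{and}\qquad e\iota_{s,t}\equiv p_{s,t}.\]
If $p_{s,t}$ is independent of $t$ for some $s$, then so is $\iota_{s,t}$.
\end{proposition}

\begin{proof}
Precomposing both families with $(\iota_s^\dagger\iota_s)^{-1/2}$, we may assume that $\iota_s^\dagger\iota_s=1$. Take $c$ and $\nu\colon A^k\to A^\ell$ from Lemma~\ref{lem:finsler} for the whole family $p_{s,t}$. Enlarge $F_A$ by two negative definite summands, setting
\[\wh F:=F_A\oplus(-P)\oplus(-A^k),\qquad \wh e:=(e,0,\nu),\qquad \wh a:=\wh e\,\wh e^{\,\dagger}=a-\nu\nu^*.\]
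For $q:=cp_{s,t}$, the matrix $\wh a-qq^*$ is invertible. Put $B:=(\wh a-qq^*)^{-1}\dot q$, where the dot is the derivative in $t$. Define $j=j_{s,t}\colon P\to\wh F$ by
\[\frac{dj}{dt}=(\wh e^{\,\dagger}-jq^*)B,\qquad j_{s,0}=\big(c\iota_s,\sqrt{c^2-1},0\big).\]
This is an inhomogeneous linear equation, so its solution exists for all $t$ and is continuous in $(s,t)$.

The difference $E=\wh ej-q$ vanishes at $t=0$ and satisfies $\dot E=-Eq^*B$. So $\wh ej=q$ for all $t$. The difference $G=j^\dagger j-1$ also vanishes at $t=0$. Since
\[j^\dagger\frac{dj}{dt}=(q^*-j^\dagger jq^*)B=-Gq^*B,\]
it satisfies $\dot G=-Gq^*B-B^*qG$. So $j^\dagger j=1$ for all $t$.

Let $\iota_{s,t}$ be $c^{-1}$ times the $F_A$-component of $j_{s,t}$. The other components lie in negative definite summands, so $\iota_{s,t}^\dagger\iota_{s,t}\geq c^{-2}$. As $\iota_{s,0}=\iota_s$, these maps are polarisations. Finally $e\iota_{s,t}-p_{s,t}$ factors through $\nu$, and $B=0$ wherever $\dot q=0$.
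\end{proof}

\section{Proof of Theorems~\ref{thm:A} and~\ref{thm:B}}\label{sec:proof}

We will use twice that $(p,t\cdot1)\colon P\oplus A^\ell\to A^\ell$ is admissible for every $p$ and every real $t\neq0$, since it is onto.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
If $h$ is a homeomorphism between blow-ups of $M$ and $N$, then \eqref{A1} holds, $f=h_+$ is an equivalence, and $\tau(f,h)=0$.

Conversely, suppose that the three conditions hold. By Theorem~\ref{thm:Kreck} and the definition of $\Gamma(M)$, there are an equivalence $f\colon\cP(M)\to\cP(N)$ and a stable homeomorphism $h$ with $\tau(f,h)=0$. After blowing up $M$ and $N$, use $h$ to identify
\[X=M\#^r\,\CP=N\#^r\,\CP,\]
and use $\wt h$ to identify the two models of $X$. Let $x,x'\in Z^r$ be the two frames of lines. We have polarisations
\[\iota_0=(\iota_M,x),\qquad \iota_1=(\iota_Nf,x')\colon P(M)\oplus A^r\longrightarrow F_A.\]
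Since $\tau(f,h)=0$, after increasing $r$ they are joined by a path of polarisations $\iota_s$. Put $q_s:=e\iota_s$.

We have $q_0\equiv(p_M,0)$ and $q_1\equiv(p_Nf,0)$. Because $f$ is an equivalence, there is a second path $p_s$ of admissible maps from $q_0$ to $q_1$, with $p_s|_{A^r}\equiv0$ for all $s$.

Add $\ell$ more copies of $\CP$ to both decompositions of $X$. Append their lines to $x$ and to $x'$, and replace $\iota_s$ by $\iota_s\oplus1$. For each $s$, let $p_{s,t}$ be the piecewise linear path through the four maps
\[(q_s,0),\qquad (q_s,s(1-s)\cdot1),\qquad (p_s,s(1-s)\cdot1),\qquad (p_s,0).\]
These paths consist of admissible maps, and they are constant for $s=0$ and $s=1$. Proposition~\ref{prop:lift} gives a new path of polarisations $\iota_{s,1}$, with the same endpoints, such that $e\iota_{s,1}\equiv(p_s,0)$.

The restriction of $\iota_{s,1}$ to $A^{r+\ell}$ is a path of positive frames from $x$ to $x'$. By \eqref{eq:ZA} it lies in $ZA$. By Remark~\ref{rem:approx} and Proposition~\ref{prop:model}\eqref{m1}, the frames $x$ and $x'$ are homotopic in $L(X)$. Theorem~\ref{thm:cancel} completes the proof.
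\end{proof}

\begin{proposition}\label{prop:realise}
Let $(P,p)$ be admissible for $c_*[M]$, and let $g\colon P\oplus A^r\to P(M)\oplus A^{r'}$ be an isomorphism. There are a $4$-manifold $N$ over $\pi$, an equivalence $f\colon(P,p)\to\cP(N)$ and a stable homeomorphism $h$ from $N$ to $M$ such that $h_+\circ(f\oplus1)$ is homotopic to $g\oplus1_{A^\ell}$.
\end{proposition}

\begin{proof}
Let $X=M\#^{r'+\ell}\,\CP$ and consider the polarisation
\[\iota=(\iota_M\oplus1)\circ(g\oplus1)\colon P\oplus A^r\oplus A^\ell\longrightarrow F_A.\]
Write $e\iota=(q,0)$, where $q$ is defined on $P\oplus A^r$, and let $\bar p=(p,0)$ on the same module. The piecewise linear path through $(q,0)$, $(q,1)$, $(\bar p,1)$ and $(\bar p,0)$ consists of admissible maps. By Proposition~\ref{prop:lift} and \eqref{eq:ZA}, $\iota$ is homotopic to a polarisation $(j,x)$ with $ej\equiv p$, where $x$ is a positive frame of $r+\ell$ vectors in $ZA$. Subtracting from $j$ its projection to the span of $x$ is a homotopy of polarisations and preserves $ej\equiv p$. So assume that $j(P)\subseteq x^\perp$.

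Approximate $x$ by a frame in $Z$ and apply Proposition~\ref{prop:split}. In a blow-up $X'$ of $X$ we obtain a decomposition $h\colon N\#^{r+\ell}\,\CP\to X'$. We also obtain a piecewise linear path $x_t$ of positive frames from $x$ to the frame of lines, lying in the submodule $ZA$ of the model of $X'$. Here we lift the homotopy from $L(X')$ to $Z$, which is possible with any prescribed endpoints because the form on $Z$ is pulled back from $L(X')$.

Let $j_t=U_tj$, with $U_t$ as in Lemma~\ref{lem:transport}. Then $(j_t,x_t)$ is a path of polarisations. Since $ex_t\equiv0$, Lemma~\ref{lem:adm} shows that each $ej_t$ is admissible. By Proposition~\ref{prop:model}, $\wt h$ identifies the model of $N$, tensored with $A$, with $x_1^\perp$. Thus $j_1$ is a polarisation for $N$, and is homotopic to $\iota_Nf$ for an isomorphism $f$. The path $ej_t$ shows that $f$ is an equivalence. The path $(j_t,x_t)$ shows that $h_+\circ(f\oplus1)$ is homotopic to $g\oplus1$.
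\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
In \eqref{B1}, the condition is necessary because of $h_+$, and sufficient by Proposition~\ref{prop:realise}. For \eqref{B2}, apply that proposition to $(P,p)=\cP(M)$, with $g$ an automorphism of $P(M)\oplus A^r$ representing an arbitrary element of $K_1(A)$.

If $M$ has a positive class, some blow-up of $M$ has a $\CP$ summand by Proposition~\ref{prop:split}, so $\cP(M)$ has the form in \eqref{B3}. Conversely, suppose that $\cP(M)$ is equivalent to $(P'\oplus A,(p',0))$. By Lemma~\ref{lem:finsler}, the path in the definition of equivalence can be taken piecewise linear. Proposition~\ref{prop:lift} then gives a polarisation $\iota$ with $e\iota\equiv(p',0)$. Its restriction to $A$ is a positive vector in $ZA$. Approximating this vector in $Z$ and clearing denominators gives a positive class.
\end{proof}

\section{Computations and examples}\label{sec:examples}

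\subsection{The indeterminacy of the torsion}

If $M$ has a positive class, then by Theorem~\ref{thm:B}\eqref{B3} every unit $u\in A^\times$ gives a self-equivalence $1\oplus u$ of $\cP(M)$. So $\Gamma(M)$ contains the image of $A^\times$.

\begin{proof}[Proof of Corollary~\ref{cor:notorsion}]
The first statement has just been shown. For finite $\pi$, the algebra $A$ is a product of matrix algebras over $\R$, $\C$ and $\mathbb H$, so units generate $K_1(A)$.

For a torsion-free group with the Haagerup property, the assembly map to the $K$-theory of the full complex $C^*$-algebra is an isomorphism~\cite{HigsonKasparov}. Hence so is the real assembly map $KO_1(B\pi)\to K_1(A)$, by~\cite{Schick}. The groups $KO_{-1}$, $KO_{-2}$ and $KO_{-3}$ of a point vanish. So if $\pi$ has cohomological dimension at most four, then $KO_1(B\pi)$ is generated by the classes coming from circles in $B\pi$. These map to the subgroup generated by $\pm\pi\subseteq A^\times$.
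\end{proof}

\begin{proposition}\label{prop:Gamma}
Let $\pi$ be a torsion-free hyperbolic group of cohomological dimension at most four, and let $M$ have a positive class. Then $\Gamma(M)$ consists of the classes $[f]\in K_1(A)$ of the self-equivalences $f$ of $\cP(M)$.
\end{proposition}

\begin{proof}
We have $\tau(f,h)=[f]-[h_+]$, so it suffices to show that $[h_+]$ lies in the subgroup generated by $\pm\pi$.

Any isometry $u$ of a nonsingular form over $\Q\pi$ acts on polarisations, and so has a class $[u_+]\in K_1(A)$. Extending $u$ by the identity, we may assume that the form is hyperbolic on a free module. This defines a homomorphism from the stable unitary group of $\Q\pi$ to $K_1(A)$. It vanishes on elementary unitary matrices, which are joined to the identity by paths, and on the interchange of a hyperbolic pair. It sends $\diag(v,(v^*)^{-1})$ to $[v]$. The quotient of the stable unitary group by these three kinds of matrices is $L_1^h(\Q\pi)$.

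By the Farrell--Jones conjectures for $\pi$ \cite{BLR,BL}, the group $K_1(\Q\pi)$ is generated by $\Q^\times$ and $\pi$, and $L_1^h(\Q\pi)\cong H_1(B\pi;\mathbb L(\Q))$. The homotopy groups of $\mathbb L(\Q)$ are the Witt group $W(\Q)$ in degrees divisible by four, and zero otherwise. So $L_1^h(\Q\pi)\cong H_1(\pi;W(\Q))$. This group is generated by the isometries that multiply a rank one summand $(q)$, $q\in\Q^\times$, by some $g\in\pi$. For these, $[u_+]$ is $[g]$ or zero. Hence $[u_+]$ always lies in the subgroup generated by $\pm\pi$.
\end{proof}

\subsection{Two-dimensional groups}\label{sec:2d}

Suppose that the chosen presentation of $\pi$ is aspherical. Then $J=0$ and $\alpha=0$. A map $p\colon P\to A^\ell$ is admissible if and only if $pp^*>0$, that is if and only if it is onto.

A path of surjections $p_t$ can be written as $p_0g_t$, for a path of automorphisms $g_t$ with $g_0=1$. It follows that the equivalence class of $\cP(M)$ is the same datum as the isomorphism class of
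\[Q(M):=\ker p_M.\]
It also follows that the classes in $K_1(A)$ of self-equivalences of $\cP(M)$ are those of automorphisms of $Q(M)$. Clearly $Q(M\#\CP)=Q(M)\oplus A$.

Let $M_0$ be the boundary of a regular neighbourhood in $\R^5$ of the presentation complex. Every class in $\pi_2(M_0)$ bounds in this neighbourhood, so $\lambda$ vanishes. Hence $ZA=\ker e$ is isotropic, and $Q(M_0)=0$. By Theorem~\ref{thm:B}, the modules $Q(M)$ with $\ks(M)=0$ are exactly the stably free $A$-modules. Their ranks determine $b^+(M)$, since a stable homeomorphism \eqref{eq:stable} has $r-r'=b^+(N)-b^+(M)$. Together with Theorem~\ref{thm:A} and Proposition~\ref{prop:Gamma}, this gives the following.

\begin{corollary}\label{cor:2d}
Let $\pi$ be a hyperbolic group with a finite aspherical presentation. The blow-up equivalence classes of $4$-manifolds over $\pi$ with a positive class and with $\ks=0$ are in bijection with
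\[\coprod_{Q}K_1(A)/\im\big(\Aut(Q)\to K_1(A)\big),\]
where $Q$ runs over the isomorphism classes of stably free $A$-modules that have $A$ as a direct summand.
\end{corollary}

\subsection{Both invariants are needed}

We now justify Examples~\ref{ex:P} and~\ref{ex:tau}. Let $V$ be the complex vector bundle over $S^{2t+1}\subseteq\C^{t+1}$ orthogonal to the position vector. It is stably trivial. It generates $\pi_{2t}(U(t))\cong\Z/t!$~\cite{Bott}, so it is nontrivial for $t\geq2$. By James~\cite{James} we may choose $t\geq j+2$ such that $V\cong V'\oplus\C^{j+1}$.

Put $k=2t+1$ and pull $V$ back along the map $T^k\to S^k$ collapsing the $(k-1)$-skeleton. It remains nontrivial by the Puppe sequence, because the attaching map of the top cell of $T^k$ has null-homotopic suspension.

By Ollivier and Wise \cite[Theorem~1.1]{OW} there is an exact sequence
\[1\longrightarrow K\longrightarrow\pi\longrightarrow\Z^k\times\Z/3\longrightarrow1\]
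in which $K$ has property~(T) and $\pi$ has a finite graphical $1/6$ small cancellation presentation. Such a group is hyperbolic and has a finite aspherical presentation~\cite{Ollivier}.

The Kazhdan projection of $K$ \cite{AW} lies in $A$. It is central because $K$ is normal, and it splits off the real $C^*$-algebra of $\Z^k\times\Z/3$ as a direct factor. Therefore
\[A\cong C(T^k;\C)\times A'\]
for some $C^*$-algebra $A'$.

For Example~\ref{ex:P}, let $r=t-j$. By Section~\ref{sec:2d} there are $M$ and $N$ with $\ks=0$ and
\[Q(M)=(V'\oplus\C)\times(A')^r,\qquad Q(N)=A^r.\]
Both manifolds have positive classes, and they have the same $b^+$. The module $Q(M)\oplus A^j$ has first factor $V$, so it is not free, whereas $Q(N)\oplus A^j$ is free.

For Example~\ref{ex:tau}, let $M=M_0\#\CP$. Let $\beta\in K^{-1}(T^k)\subseteq K_1(A)$ have nonzero Chern character in degree $k$. By Theorem~\ref{thm:B}\eqref{B2} there are manifolds $N_i$, $i\in\Z$, for which $\tau(M,N_i)$ is represented by $i\beta$. The same class represents the torsion after $j$ copies of $\CP$ are added to both manifolds.

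Since $Q(M\#^j\,\CP)=A^{j+1}$, the group $\Gamma(M\#^j\,\CP)$ is the image of $GL_{j+1}(A)$. The Chern character of a map $T^k\to GL_{j+1}(\C)$ vanishes in degrees above $2j+1$, and $k>2j+1$. So the classes $i\beta$ are distinct modulo $\Gamma(M\#^j\,\CP)$, and no two of the manifolds $N_i\#^j\,\CP$ are blow-up equivalent.

\end{document}
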